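\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ag}{\mathcal{A}_g}
\newcommand{\Tg}{\mathcal{T}_g}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\width}{width}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Shimura varieties of higher rank and \\ the Torelli locus modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

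\tableofcontents

\section{Introduction}
\label{sec:intro}

Can a Shimura subvariety of $\Ag$ that does not consist of Jacobians fall into the Torelli locus after reduction modulo a prime? This is the analogue in characteristic $p$ of the problem of Coleman and Oort, for which we refer to \cite{MO}. Throughout, $\Tg\subset\Ag$ denotes the \emph{closed} Torelli locus. Its geometric points are the polarized products of Jacobians of smooth curves.

Over the complex numbers much is known. Hain \cite{Hain} treated most Shimura varieties of higher rank, and Moonen \cite{Moonen} used this to reduce the problem to three cases. Hilbert modular varieties were excluded by de Jong and Zhang \cite{dJZ} for $g\geq5$, and genus four was completed by Bainbridge and M\"oller \cite{BM}. In a recent preprint, Chen \cite{Chen} shows that for $g\geq1000$ no special subvariety of positive dimension lies generically in the locus of Jacobians of smooth curves.

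If a special subvariety is not contained in $\Tg$, then neither are its reductions, apart from finitely many primes. These primes depend on the subvariety, and each subvariety has infinitely many Hecke translates. The results above therefore leave the question open for every fixed $p$. We answer it, for all $p$ and all $g$, for Shimura varieties having a sufficiently large cusp. The size of a cusp is measured by its \emph{cone}, the self-adjoint cone that is subdivided in a toroidal compactification.

\begin{theorem}
\label{thm:special}
Let $Z\subset\Ag$ be a special subvariety with $\QQ$-simple adjoint group. Suppose that $Z$ has a rational boundary component whose cone is none of the following six:
\[
\RR_{>0},\quad \RR_{>0}^2,\quad \RR_{>0}^3,\quad
\mathrm{Sym}_2^+(\RR),\quad \mathrm{Sym}_3^+(\RR),\quad \mathrm{Herm}_2^+(\CC).
\]
Then for every prime $\fp$ of $\overline{\QQ}$, the reduction of $Z$ modulo $\fp$ is not contained in $\Tg$.
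\end{theorem}

The reduction is the special fiber of the closure of $Z$ in $\Ag$. There is no hypothesis on the symplectic representation, on the level at $p$, or on the ramification of $p$. The theorem applies to every cone of rank at least four. It covers the groups $\mathrm{Sp}_{2n}$ over a totally real field of degree $d$ with $dn\geq4$, the groups $\mathrm{SO}(2,n)$ over $\QQ$ with $n\geq5$, and the unitary groups of Hermitian forms of Witt index at least three. In particular, the theorems of \cite{dJZ} and \cite{BM} hold in every characteristic:

\begin{cor}
\label{cor:hilbert}
For $g\geq4$, no component of the real multiplication locus in $\Ag$ has a reduction contained in $\Tg$.
\end{cor}

For real multiplication we also obtain a statement up to arbitrary, possibly inseparable, isogeny.

\begin{theorem}
\label{thm:RM}
Let $k$ be an algebraically closed field, and let $A$ be the geometric generic abelian variety with real multiplication by a totally real field of degree $d\geq4$ over $k$. Let $m\geq1$, and let $B$ be an abelian variety over $k$, possibly zero, which is ordinary if $k$ has positive characteristic. Then $A^m\times B$ is not isogenous to a product of Jacobians. The same holds if $A$ is the geometric generic principally polarized abelian variety of dimension $d\geq4$.
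\end{theorem}

For $k=\CC$ and $B=0$, the last assertion is due to de Gaay Fortman and Schreieder \cite{dGFS}. The bound $d\geq4$ is sharp, since $\Tg=\Ag$ for $g\leq3$ by \cite{OU}. For the same reason the first five cones in Theorem~\ref{thm:special} are true exceptions. We do not know whether the sixth is one, and our method says nothing about compact Shimura varieties.

The arguments of \cite{Hain} and \cite{dJZ} rest on the rigidity of homomorphisms from lattices to mapping class groups \cite{FM}, which is not available modulo $p$. We work instead in a formal neighborhood of the cusp. The cone of the cusp is not polyhedral, so it crosses a wall of the second Voronoi decomposition. This wall gives a copy of $\Gm$ in the boundary of $\Ag$, and we show that the stable curves above it vary in a family parametrized by $\Gm$ itself. Some cross-ratio of four nodes is non-constant in this family. It must take the three values $0$, $1$ and $\infty$, whereas $\Gm$ has only two ends. The curve therefore degenerates at a point where its Jacobian does not, and this forces the dual graph to fall apart after removing one vertex and at most one edge. Such a separation is incompatible with the Jordan algebra of the cusp, unless this algebra is very small.

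We take from \cite{BM} the weights on dual graphs, the linear independence of their squares, and the observation that the cross-ratio attached to two loops with a single common vertex is a character of the boundary torus.

Section~\ref{sec:cusp} describes the degenerations that occur at a cusp. Section~\ref{sec:jordan} contains the linear algebra. In Section~\ref{sec:reduction} we reduce both theorems to a statement about a single wall. Section~\ref{sec:descent} constructs the family of stable curves along the wall, and Section~\ref{sec:cross} finds the separation.

\section{Degenerations at a cusp}
\label{sec:cusp}

In this section we collect the facts about degenerating abelian varieties and curves that we need. The field $k$ is algebraically closed of arbitrary characteristic, and $X\neq0$ is a lattice. We regard a bilinear form on $X_\QQ$ as a map $X_\QQ\to X_\QQ^*$.

\paragraph{Jordan spaces.}

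A \emph{Jordan space} on $X$ is a $\QQ$-vector space $J$ of symmetric bilinear forms on $X_\QQ$, containing a positive definite form $Q_0$, such that
\[
\cJ=Q_0^{-1}J\subset\mathrm{End}(X_\QQ)
\]
is closed under squaring. Then $\cJ$ is a Jordan algebra of self-adjoint operators. The condition does not depend on $Q_0$, since $\alpha\beta^{-1}\alpha\in\cJ$ for $\alpha,\beta\in\cJ$ with $\beta$ invertible. We write $C\subset J_\RR$ for the cone of positive definite forms.

For $\gamma\in X_\QQ$ put $J\gamma=\{Q(\gamma,\cdot):Q\in J\}\subset X_\QQ^*$. The \emph{width} of $J$ is
\[
\width(J)=\min_{0\neq\gamma\in X_\QQ}\dim J\gamma.
\]

\paragraph{Linear families.}

Let $\nu(\gamma,\gamma')\in J^*$ be evaluation at $(\gamma,\gamma')\in X\times X$, and let $M\subset J^*$ be a lattice containing all these elements. By a \emph{subcone} we mean a nonzero closed rational polyhedral cone $\sigma\subset C\cup\{0\}$. Let $M_\sigma$ be the image of $M$ in the dual of the span of $\sigma$, and let
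\[
R_\sigma=k[[\,q^\nu:\nu\in\sigma^\vee\cap M_\sigma\,]].
\]
This is a complete normal local domain. We denote its fraction field by $K_\sigma$.

Fix a principally polarized abelian variety $B$ over $k$, a homomorphism $c\colon X\to B(k)$, and a symmetric trivialization $\tau_0$ of the pullback by $c\times c$ of the inverse Poincar\'e biextension. We apply Mumford's construction \cite[Chapter~III]{FC} to the periods
\[
\tau(\gamma,\gamma')=\tau_0(\gamma,\gamma')\,q^{\nu(\gamma,\gamma')}.
\]
The result is a semi-abelian scheme $G_\sigma$ over $R_\sigma$, which is abelian and principally polarized where the monomials are invertible. Its special fiber is an extension of $B$ by $\Hom(X,\Gm)$. Write $A_\sigma$ for its generic fiber. We call the collection of all $G_\sigma$ a \emph{linear family of type $J$}.

We say that the family \emph{lies in $\Tg$} if $A_\sigma\in\Tg$ for one subcone $\sigma$ of full dimension. Then $A_{\sigma'}\in\Tg$ for every subcone $\sigma'$. Indeed, choose a subcone $\sigma''$ whose interior contains $(\sigma\cup\sigma')\setminus\{0\}$. The construction commutes with base change, the map $R_{\sigma''}\to R_\sigma$ is injective, and $A_{\sigma'}$ is a specialization of $A_{\sigma''}$.

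For $B=0$ and $\tau_0=1$ we obtain the \emph{Tate family}, with generic fibers $E_\sigma$. Given an integer $e\geq1$, we may enlarge $M$ so that it contains the $\nu(\gamma,\gamma')/e$. Then
\[
E_\sigma[e]=\Hom(X,\mu_e)\times X/eX
\]
is defined over $k$.

\begin{lemma}
\label{lem:quotient}
Let $\sigma$ have full dimension, let $B$ be any abelian variety over $k$, and let $N\subset E_\sigma[e]\times B[e]$ be a subgroup scheme defined over $k$. Then $(E_\sigma\times B)/N$, with any principal polarization that it carries over $\overline{K}_\sigma$, belongs to a linear family whose Jordan space has the same width as $J$.
\end{lemma}

\begin{proof}
We use the equivalence between degenerations and degeneration data \cite[Chapter~III]{FC}. The Raynaud extension of the quotient is $\Hom(X,\Gm)\times B$ modulo its intersection with $N$, so it is defined over $k$. Each period is the product of a $k$-point and a point of the torus with monomial coordinates. A polarization is a morphism between such data and is defined over $k$. If it is principal, it identifies the period lattice with the character lattice by some $u\in\mathrm{GL}(X_\QQ)$, and the forms $Qu$ with $Q\in J$ are symmetric. We thus obtain a linear family of type $Ju$. Its Jordan algebra is $u^{-1}\cJ u$, so the width is unchanged.
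\end{proof}

\paragraph{Cusps of special subvarieties.}

Let $Z\subset\Ag$ be a special subvariety with $\QQ$-simple adjoint group, and let $V$ be the corresponding rational symplectic representation. The adjoint group is the restriction of scalars of an absolutely simple group over a totally real field $F$. We recall the structure at a rational boundary component $\mathcal{F}$ from \cite[Chapter~III]{AMRT} and \cite[Chapter~4]{Pink}.

Choose a rational Levi subgroup of the associated parabolic group. It splits the weight filtration as
\[
V=X_\QQ\oplus V_B\oplus X_\QQ^*.
\]
Let $U$ be the center of the unipotent radical and let $U^-$ be its opposite. Then $J=\Lie U$ is a space of symmetric maps $X_\QQ\to X_\QQ^*$, and the cone of $\mathcal{F}$ is the cone $C$ of positive definite elements. For rational $Q_0\in C$, the Jacobson--Morozov theorem gives $Q_0^{-1}\in\Lie U^-$. The identity
\[
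[Q,[Q,Q_0^{-1}]]=-2\,QQ_0^{-1}Q
\]
shows that $J$ is a Jordan space. Its Jordan algebra is simple with center $F$.

The group generated by $U$ and $U^-$ acts trivially on $V_B$, and its symmetric domain is the tube $J_\RR+iC$. The product $(J_\RR+iC)\times\mathcal{F}$ embeds in the symmetric domain of $Z$. Its points give the direct sum of a Hodge structure on $X_\QQ\oplus X_\QQ^*$, with period matrix in the tube, and a Hodge structure on $V_B$, determined by the point of $\mathcal{F}$.

\begin{prop}
\label{prop:reduction}
For every prime $\fp$, the reduction of $Z$ modulo $\fp$ contains a member $A_\sigma$, with $\sigma$ of full dimension, of a linear family having the same width as $\Lie U$.
\end{prop}

\begin{proof}
Choose a special point of $\mathcal{F}$. It gives an abelian variety $B$ with complex multiplication. Over the tube, the abelian varieties parametrized by $Z$ are the quotients of $E\times B$ by a constant finite subgroup $N$, where $E$ is the analytic Tate family of type $J$.

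Choose a number field over which $B$ and $N$ are defined and $B$ has good reduction. Let $\mathcal{O}$ be its local ring at $\fp$, and let $S$ be the spectrum of $\mathcal{O}[[q^\nu:\nu\in\sigma^\vee\cap M]]$ with the monomials inverted. The Tate family is an abelian scheme over $S$. The closure $\overline N$ of $N$ in $\Hom(X,\mu_e)\times X/eX\times B[e]$ is finite and flat over $\mathcal{O}$. Thus $(E\times B)/\overline N$ is an abelian scheme over $S$, and the principal polarization of its generic fiber extends because $S$ is normal.

The generic point of $S$ maps to $Z$, since over $\CC$ Mumford's construction is the formal completion of the analytic one. Hence all of $S$ maps to the closure of $Z$. We conclude by applying Lemma~\ref{lem:quotient} to the fiber over $\fp$.
\end{proof}

\paragraph{Weights of a graph.}

Let $\Gamma$ be a finite graph, not necessarily connected, with $H_1(\Gamma;\ZZ)=X$. The \emph{weight} of an oriented edge $e$ is the functional $r_e\in X^*$ giving the multiplicity of $e$ in a cycle. It vanishes exactly when $e$ is a bridge. We do not distinguish weights that differ by a sign. Define
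\[
\sigma(\Gamma)=\sum_e\RR_{>0}\,r_e^2,\qquad W(\Gamma)=\sum_e\QQ\,r_e^2.
\]
We use two known facts.
\begin{itemize}
\item[(W1)] The squares of the distinct nonzero weights are linearly independent \cite{AB}, \cite[Theorem~3.1]{BM}.
\item[(W2)] The cone $\sigma(\Gamma)$ is the relative interior of a cone of the second Voronoi decomposition \cite{Nam}, \cite{AB}. In particular, if $\sigma(\Gamma')$ meets $\overline{\sigma(\Gamma)}$, then it is the relative interior of a face of $\overline{\sigma(\Gamma)}$.
\end{itemize}

\paragraph{Stable reduction.}

Consider a linear family that lies in $\Tg$, and a subcone $\sigma$. Over $\overline K_\sigma$ we have $A_\sigma=\prod\Jac(Y_i)$ with smooth curves $Y_i$. We mark the origin on each $Y_i$ of genus one, and we let $Y$ be the disjoint union of the $Y_i$.

Let $w$ be a valuation of $\overline K_\sigma$, of any rank, whose valuation ring dominates $R_\sigma$. Let $\Gamma_w$ be the dual graph of the stable reduction of $Y$ at $w$. The node corresponding to an edge $e$ has a local equation $xy=z_e$, and $\ell(e)=w(z_e)>0$ is the \emph{length} of $e$. Semi-abelian models over a normal base are unique \cite[I.2.7]{FC}, so the generalized Jacobian of the stable model is the pullback of $G_\sigma$. This identifies $H_1(\Gamma_w;\ZZ)$ with $X$.

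\begin{lemma}
\label{lem:monodromy}
For $\gamma,\gamma'\in X$ we have
\[
\sum_e\ell(e)\,r_e(\gamma)r_e(\gamma')=w\bigl(q^{\nu(\gamma,\gamma')}\bigr).
\]
\end{lemma}

\begin{proof}
For a discrete valuation, both sides compute the monodromy pairing, the left side by the Picard--Lefschetz formula \cite[IX, \S12]{SGA} and the right side by \cite[Chapter~III]{FC}.

In general, the stable model and the equations of its nodes are defined over a normal noetherian local ring $S$ that dominates $R_\sigma$ and is dominated by $w$. By the discrete case, the quotient of $\prod_e z_e^{r_e(\gamma)r_e(\gamma')}$ by $q^{\nu(\gamma,\gamma')}$ is a unit in every discrete valuation ring dominating $S$. It is therefore a unit of $S$.
\end{proof}

\section{Properties of Jordan spaces}
\label{sec:jordan}

We first bound the width from below, and then give two conditions that force it to be small. For the structure of formally real Jordan algebras we refer to \cite[Chapters~IV and~V]{FK}.

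\begin{prop}
\label{prop:width}
Suppose that $\cJ$ is simple. Let $d$ be the degree of its center, and let $r$ be the rank and $a$ the Peirce constant of the simple factors of $\cJ_\RR$. Then
\[
\width(J)\geq d\,\bigl(1+(r-1)a\bigr).
\]
In particular, $\width(J)\geq4$ unless $C$ is one of the six cones in Theorem~\ref{thm:special}.
\end{prop}

\begin{proof}
The space $X_\QQ$ is a vector space over the center. A nonzero $\gamma\in X_\QQ$ therefore has a nonzero component at each of the $d$ real places, and it suffices to treat one simple real factor.

Choose orthogonal primitive idempotents $\epsilon_1,\ldots,\epsilon_r$ in this factor with $\epsilon_1\gamma\neq0$. A nonzero element $x_j$ of the Peirce space $\cJ_{1j}$ exchanges $\epsilon_1X_\RR$ and $\epsilon_jX_\RR$ and kills the other summands, and its square is a positive multiple of $\epsilon_1+\epsilon_j$. For $\alpha=c\epsilon_1+\sum_{j>1}x_j$ we have $\epsilon_j\alpha\gamma=x_j\epsilon_1\gamma$. Hence $\alpha\gamma=0$ implies that all $x_j$ vanish, and then that $c=0$. These $\alpha$ form a space of dimension $1+(r-1)a$.

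The bound is at most three only if $r=1$ and $d\leq3$, or if $d=1$ and $(r,a)$ is $(2,1)$, $(3,1)$ or $(2,2)$.
\end{proof}

\begin{lemma}
\label{lem:polyhedral}
If $\overline C$ is a rational polyhedral cone, then $\width(J)=1$.
\end{lemma}

\begin{proof}
The extremal rays of $\overline C$ are spanned by the primitive idempotents of $\cJ_\RR$. A simple factor of rank at least two has infinitely many of these, so $\cJ_\RR\cong\RR^r$. A primitive idempotent $\epsilon$ spans a rational ray, hence is rational. For nonzero $\gamma\in\epsilon X_\QQ$ we have $\cJ\gamma=\QQ\gamma$.
\end{proof}

Let $J_0\subset J$ be a hyperplane containing a positive definite form. A \emph{separation} for $J_0$ is a pair of subspaces $X_1,X_2\subset X_\QQ$ such that
\begin{itemize}
\item $X_1+X_2$ has codimension at most one,
\item the forms in $J_0$ vanish on $X_1\times X_2$, and
\item the forms in $J\setminus J_0$ have rank exactly one on $X_1\times X_2$.
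\end{itemize}

\begin{prop}
\label{prop:separation}
If a hyperplane $J_0$ admits a separation, then $\width(J)\leq3$.
\end{prop}

\begin{proof}
Use a positive definite $Q_0\in J_0$ to define $\cJ$, and write $\langle\cdot,\cdot\rangle$ for $Q_0$. The spaces $X_1$ and $X_2$ are orthogonal. There are nonzero vectors $\gamma_i\in X_i$ and a nonzero linear form $\lambda$ on $\cJ$ such that
\begin{equation}
\label{eq:rankone}
\langle\alpha x,y\rangle=\lambda(\alpha)\langle x,\gamma_1\rangle\langle y,\gamma_2\rangle
\qquad(\alpha\in\cJ,\ x\in X_1,\ y\in X_2).
\end{equation}
Put $X_i'=X_i\cap\gamma_i^\perp$. Let $z\in X_\RR$ be a unit vector orthogonal to $X_1+X_2$, or $z=0$ if there is none.

Take $x\in X_1$ and $y\in X_2'$. By \eqref{eq:rankone}, the vector $\alpha y$ is orthogonal to $X_1$, and the component of $\alpha x$ in $X_2$ is $\lambda(\alpha)\langle x,\gamma_1\rangle\gamma_2$. Applying \eqref{eq:rankone} to $\alpha^2\in\cJ$ gives
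\begin{equation}
\label{eq:square}
0=\langle\alpha x,\alpha y\rangle
=\lambda(\alpha)\langle x,\gamma_1\rangle\langle\alpha\gamma_2,y\rangle
+\langle\alpha x,z\rangle\langle\alpha y,z\rangle.
\end{equation}
For $x\in X_1'$ this says that $\langle\alpha x,z\rangle\langle\alpha y,z\rangle$ vanishes on $\cJ\times X_1'\times X_2'$. One of the two factors must vanish identically. By symmetry we may assume that it is the second.

Now put $x=\gamma_1$ in \eqref{eq:square}. We find that $\lambda(\alpha)\langle\alpha\gamma_2,y\rangle$ vanishes identically, so $\cJ\gamma_2$ is orthogonal to $X_2'$. It is orthogonal to $X_1'$ by \eqref{eq:rankone}. Since $X_1'\oplus X_2'$ has codimension at most three, $\dim\cJ\gamma_2\leq3$.
\end{proof}

\section{Reduction to a single wall}
\label{sec:reduction}

Both theorems of the introduction follow from a statement about linear families.

\begin{theorem}
\label{thm:linear}
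If a linear family of type $J$ lies in $\Tg$, then $\width(J)\leq3$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:special} and Corollary~\ref{cor:hilbert}]
By Propositions~\ref{prop:reduction} and~\ref{prop:width}, a reduction of $Z$ contained in $\Tg$ would give a linear family of width at least four that lies in $\Tg$. This contradicts Theorem~\ref{thm:linear}. For the corollary, the cone of a cusp is $\RR_{>0}^g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:RM}]
Let $F$ be the field of real multiplication. The Tate family of the forms $\Tr(axy)$ on $\mathcal{O}_F$, with $a\in F$, is the universal family over the completion of a Hilbert modular variety at a cusp \cite{Rap}. Its generic fiber for a cone of full dimension is thus, up to isogeny, a base change of $A$. Hence $A^m$ becomes isogenous to the Tate family $E_\sigma$ of the forms
\[
\Tr\bigl(a(x_1y_1+\cdots+x_my_m)\bigr),\qquad a\in F,
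\]
on $X=\mathcal{O}_F^m$. This Jordan space has width $d$.

Suppose that $(E_\sigma\times B)/N$ is a product of Jacobians over $\overline K_\sigma$, where $N$ is killed by $e$. The group scheme $E_\sigma[e]\times B[e]$ is the product of an \'etale and a multiplicative group scheme over $k$. Its subgroup $N$ is therefore defined over $k$. Lemma~\ref{lem:quotient} and Theorem~\ref{thm:linear} now give $d\leq3$.

For the generic principally polarized abelian variety we argue in the same way, starting from the Tate family of all symmetric forms on $\ZZ^d$.
\end{proof}

A \emph{wall} of $J$ is a hyperplane $J_0\subset J$ together with a positive definite form $Q_0\in J_0$, such that every graph $\Gamma$ with $Q_0\in\sigma(\Gamma)$ satisfies $W(\Gamma)\cap J=J_0$.

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Suppose that $\width(J)\geq4$. The next two propositions produce a wall and a separation for it. This contradicts Proposition~\ref{prop:separation}.
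\end{proof}

\begin{prop}
\label{prop:wall}
If a linear family of type $J$ lies in $\Tg$ and $\width(J)\geq2$, then $J$ has a wall.
\end{prop}

\begin{prop}
\label{prop:main}
If a linear family of type $J$ lies in $\Tg$ and $\width(J)\geq4$, then every wall of $J$ admits a separation.
\end{prop}

The first of these is short. The second is proved in Sections~\ref{sec:descent} and~\ref{sec:cross}.

\begin{proof}[Proof of Proposition~\ref{prop:wall}]
Choose $Q\in C$ outside all rational hyperplanes of $J_\RR$, and a subcone $\sigma$ containing $Q$ in its interior. Let $w$ extend the monomial valuation $q^\nu\mapsto\nu(Q)$ of $R_\sigma$. Lemma~\ref{lem:monodromy} gives $Q\in\sigma(\Gamma_w)$, and hence $J\subset W(\Gamma_w)$. Thus
\[
\Pi=J_\RR\cap\overline{\sigma(\Gamma_w)}
\]
is a rational polyhedral cone of full dimension in $\overline C$. By Lemma~\ref{lem:polyhedral} it is not all of $\overline C$, so one of its facets meets $C$. Let $J_0$ be the rational span of this facet, and let $Q_0\in C$ be a rational point of its relative interior.

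By (W1), the coefficients of the $r_e^2$ are linear coordinates on $W(\Gamma_w)$. The facet is cut out by one of them, which does not vanish identically on $J$. The smallest face of $\overline{\sigma(\Gamma_w)}$ through $Q_0$ contains the facet and lies in the zero set of this coordinate. Its span therefore meets $J$ exactly in $J_0$. By (W2), this span is $W(\Gamma)$ for every $\Gamma$ with $Q_0\in\sigma(\Gamma)$.
\end{proof}

\section{Stable curves along the wall}
\label{sec:descent}

From now on we keep the hypotheses of Proposition~\ref{prop:main} and fix a wall $(J_0,Q_0)$. We may assume that $Q_0$ is primitive in the lattice dual to $M$. Choose $Q_1\notin J_0$ such that $Q_0,Q_1$ is part of a basis of this lattice, and let $\sigma$ be the subcone spanned by $nQ_0\pm Q_1$ for some large $n$. Then
\[
R_\sigma=k[[\,st^j:|j|\leq n\,]],\qquad
q^{\nu(\gamma,\gamma')}=s^{Q_0(\gamma,\gamma')}\,t^{Q_1(\gamma,\gamma')}.
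\]
The $s$-adic valuation dominates $R_\sigma$ and has residue field $\kappa=k(t)$. Extend it to a valuation $w$ of $\overline K_\sigma$, with residue field $\overline\kappa$.

Let $Y_0$ be the stable reduction of $Y$ at $w$. It is a curve over $\overline\kappa$ with dual graph $\Gamma=\Gamma_w$. Put $W=W(\Gamma)$. By Lemma~\ref{lem:monodromy} we have $Q_0\in\sigma(\Gamma)$, so
\[
J_0\subset W\quad\text{and}\quad Q_1\notin W.
\]

\begin{lemma}
\label{lem:girth}
Every nonzero cycle in $\Gamma$ passes through edges of at least three distinct weights.
\end{lemma}

\begin{proof}
Since $J_0\subset W$, the space $J_0\gamma$ lies in the span of the $r_e$ with $r_e(\gamma)\neq0$. Its dimension is at least $\dim J\gamma-1\geq3$.
\end{proof}

\paragraph{The field of definition.}

We call a half-edge of $\Gamma$ \emph{essential} if its edge is not a bridge. We identify the half-edges at a vertex $v$ with points on the normalization $Y_v$ of the corresponding component. The Jacobian of $Y_v$ is a factor of $B_{\overline\kappa}$, so it is defined over $k$. Let $\kappa'$ be the perfect closure of $\kappa$. It is equal to $k(t)$ in characteristic zero and to the union of the fields $k(t^{1/p^i})$ otherwise.

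\begin{prop}
\label{prop:descent}
If $Y_v$ is rational, then the cross-ratio of any four essential half-edges at $v$ lies in $\kappa'$. If $Y_v$ has positive genus, then the difference of any two essential half-edges at $v$ is a $k$-point of $\Jac(Y_v)$.
\end{prop}

\begin{proof}
Let $D\subset\Aut(\overline K_\sigma/K_\sigma)$ be the decomposition group of $w$. It surjects onto $\Aut(\overline\kappa/\kappa)$. An element $\rho\in D$ acts semilinearly on the base change of $G_\sigma$ to the valuation ring of $w$. The special fiber of $G_\sigma$ is defined over $k$, so $\rho$ acts trivially on $X$ and preserves each abelian subvariety of $B_{\overline\kappa}$. It therefore preserves each indecomposable factor $\Jac(Y_i)$.

By the precise Torelli theorem \cite{Serre}, every isomorphism of polarized Jacobians is, up to sign, induced by an isomorphism of curves. Thus there is a $\rho$-semilinear automorphism of $Y_i$ that induces $\varepsilon\rho$ on $\Jac(Y_i)$, with $\varepsilon=\pm1$. It extends to the stable model. We obtain an automorphism $\phi$ of the corresponding component of $\Gamma$, acting on homology by $\varepsilon$.

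Delete the bridges from this component, and let $\Delta$ be one of the remaining pieces that contains an edge. It is preserved by $\phi$, and it is not a circle by Lemma~\ref{lem:girth}. The automorphism group of a connected graph without leaves and with first Betti number at least two acts faithfully on homology. Hence $\phi$ is the identity on $\Delta$ if $\varepsilon=1$, and it is an involution on $\Delta$ if $\varepsilon=-1$.

Suppose that $\varepsilon=-1$. Then $T=\Delta/\phi$ is a tree, so $\Delta$ is hyperelliptic in the sense of \cite{BN}. No edge is fixed pointwise, as its weight would equal its negative. Thus the fixed set $\Phi$ is finite, and $\Delta$ consists of two copies of $T$ glued along $\Phi$. All leaves of $T$ lie in $\Phi$. The closure of a component of $T\setminus\Phi$ is a tree, and it has two leaves joined by a path through at most one branch point. The preimage of this path is a cycle in $\Delta$. The weight is constant along a segment without branch points, and edges exchanged by $\phi$ have the same weight up to sign. So this cycle meets at most two distinct weights, contradicting Lemma~\ref{lem:girth}.

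We conclude that $\varepsilon=1$ on every component of $\Gamma$ containing a cycle, and that $\phi$ fixes all essential half-edges. The cross-ratios and differences in the statement are therefore invariant under $\Aut(\overline\kappa/\kappa)$, that is, they are defined over $\kappa'$. Finally $B(\kappa')=B(k)$, because an abelian variety contains no rational curves.
\end{proof}

\paragraph{Further degenerations.}

By a \emph{place} $P$ we mean a nontrivial valuation $\ord_P$ of $\overline\kappa$ over $k$. We call $P$ \emph{interior} if $\ord_P(t)=0$. Let $\Gamma_P$ be the dual graph of the stable reduction of $Y_0$ at $P$. This is also the graph attached to the composite of $w$ and $\ord_P$, a valuation which again dominates $R_\sigma$.

The contraction $\Gamma_P\to\Gamma$ induces the identity of $X$. So $\Gamma_P$ arises from $\Gamma$ by replacing each vertex with a tree. We call the edges of these trees \emph{new} and write $\ell_P(f)$ for their lengths. The weight of a new edge is the sum of the weights of the half-edges on one side of it. We apply Lemma~\ref{lem:monodromy} to the composite valuation and reduce modulo $W$, which contains $Q_0$. This gives
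\begin{equation}
\label{eq:key}
\sum_{f\text{ new}}\ell_P(f)\,r_f^2\equiv\ord_P(t)\,Q_1\pmod W.
\end{equation}

\begin{lemma}
\label{lem:interior}
At an interior place, the weight of each new edge is zero or a weight of $\Gamma$.
\end{lemma}

\begin{proof}
The left side of \eqref{eq:key} lies in $W$ and has positive coefficients. Now use (W1) for $\Gamma_P$.
\end{proof}

A vertex $v$ is \emph{moving} if $Y_v$ is rational and some four essential half-edges at $v$ have cross-ratio outside $k$.

\begin{lemma}
\label{lem:moving}
The graph $\Gamma$ has a moving vertex.
\end{lemma}

\begin{proof}
Take a place $P$ with $\ord_P(t)>0$. Since $Q_1\notin W$, equation \eqref{eq:key} provides a new edge $f$ with $r_f^2\notin W$. Let $v$ be the vertex whose tree contains $f$. There are at least two essential half-edges of $v$ on each side of $f$, since otherwise $r_f$ would be zero or a weight of $\Gamma$.

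Suppose that $Y_v$ has positive genus. Its Jacobian is constant and indecomposable, so $Y_v$ has good reduction at $P$. The differences of the essential half-edges are nonzero constants by Proposition~\ref{prop:descent}, so these points remain distinct in the reduction. Then one side of $f$ contains at most one of them, a contradiction.

Hence $Y_v$ is rational. Two essential half-edges from each side of $f$ have a cross-ratio that degenerates at $P$, and so it is not constant.
\end{proof}

\section{Cross-ratios at a moving vertex}
\label{sec:cross}

Fix a moving vertex $v$, and let $H$ be the set of essential half-edges at $v$. Consider a subgraph $\Gamma'\subset\Gamma$ containing $H$. We say that two elements of $H$ are \emph{linked in $\Gamma'$} if they lie in the same component of the topological space $\Gamma'\setminus\{v\}$. This is an equivalence relation. Two distinct half-edges are linked exactly when a simple loop in $\Gamma'$ enters and leaves $v$ through them.

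\paragraph{The third value of the cross-ratio.}

The next lemma uses that $\Gm$ has only two ends.

\begin{lemma}
\label{lem:cut}
There is a subgraph $\Gamma'$, obtained from $\Gamma$ by deleting at most one edge and containing $H$, in which $H$ has at least two linkage classes. Each class has at least two elements.
\end{lemma}

\begin{proof}
Every essential half-edge lies on a simple loop, so each linkage class in $\Gamma$ has at least two elements. If there is more than one class, we take $\Gamma'=\Gamma$. Suppose that there is only one.

By Proposition~\ref{prop:descent}, some four elements of $H$ have a cross-ratio that is a non-constant rational function of $t$ or of some $t^{1/p^i}$. It takes the values $0$, $1$ and $\infty$ at three distinct points of the projective line, and at most two of these lie over $t=0$ and $t=\infty$. So there is an interior place $P$ at which the cross-ratio degenerates. The tree replacing $v$ in $\Gamma_P$ then has an edge $f$ that divides $H$ into two sets $H_1$ and $H_2$, each with at least two elements.

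A simple loop through $v$ has $r_f\neq0$ exactly when it uses one half-edge from each set. Such loops exist, so $r_f\neq0$. By Lemma~\ref{lem:interior} we have $r_f=\pm r_e$ for an edge $e$ of $\Gamma$. Thus a simple loop through $v$ contains $e$ exactly when it uses one half-edge from each set.

Any element of $H_i$ lies on a simple loop together with a second element of $H_i$, and this loop avoids $e$. So $e$ is not incident to $v$, and the linkage classes in $\Gamma'=\Gamma\setminus e$ are $H_1$ and $H_2$.
\end{proof}

\paragraph{Mixed cross-ratios.}

Fix $\Gamma'$ as in the lemma. We call the cross-ratio
\[
[a,a';b,b']=\frac{(a-b)(a'-b')}{(a-b')(a'-b)}
\]
\emph{mixed} if $a\neq a'$ lie in one linkage class and $b\neq b'$ lie in another. The following is the form that we need of \cite[Lemma~2.2]{BM}.

\begin{lemma}
\label{lem:monomial}
Every mixed cross-ratio is a monomial $ct^j$ with $c\in k^*$ and $j\in\ZZ$. More precisely, $j=\pm Q_1(\gamma,\gamma')$, where $\gamma$ and $\gamma'$ are simple loops in $\Gamma'$ through $a,a'$ and through $b,b'$.
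\end{lemma}

\begin{proof}
The two loops meet only in $v$, so all forms in $W$ vanish on $(\gamma,\gamma')$. In $\Gamma_P$ they overlap only within the tree replacing $v$. The order of the cross-ratio at $P$ is the signed length of this overlap. With suitable orientations, \eqref{eq:key} gives
\[
\ord_P[a,a';b,b']=\sum_{f\text{ new}}\ell_P(f)\,r_f(\gamma)r_f(\gamma')=\ord_P(t)\,Q_1(\gamma,\gamma')
\]
for every place $P$. An element of $\overline\kappa^*$ of order zero at all places is constant.
\end{proof}

\begin{lemma}
\label{lem:nonconstant}
Some mixed cross-ratio is not constant.
\end{lemma}

\begin{proof}
Suppose that they are all constant. Choose $a,a'$ in one class and $b,b'$ in another, and normalize $a=0$, $a'=\infty$ and $b=1$. The cross-ratios with $a,a'$ show that all points of the second class lie in $k$. The cross-ratios with $b,b'$ then show that all points of the first class are constant.

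If $x,x'$ are distinct points of a further class, then $x'=cx$ with $c\in k\setminus\{0,1\}$, and
\[
\frac{(x-1)(cx-b')}{(x-b')(cx-1)}\in k.
\]
The left side is a non-constant rational function of $x$, since it has a zero at $x=1$. Hence $x\in k$. All points of $H$ are now constant, which contradicts the choice of $v$.
\end{proof}

\begin{lemma}
\label{lem:three}
If two linkage classes each have at least three elements, then all mixed cross-ratios between them are constant.
\end{lemma}

\begin{proof}
Take $a_1,a_2,a_3$ in one class and $b_1,b_2,b_3$ in the other, in a coordinate in which they are finite. For $\pi\in S_3$ put
\[
m_\pi=\prod_{i=1}^3\frac{a_i-b_{\pi(i)}}{a_i-b_i}.
\]
The matrix $(a_i-b_j)$ has rank at most two, and each of its entries occurs in one even and one odd term of its determinant. Therefore
\begin{equation}
\label{eq:det}
\sum_{\pi\text{ even}}m_\pi=\sum_{\pi\text{ odd}}m_\pi,
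\qquad
\prod_{\pi\text{ even}}m_\pi=\prod_{\pi\text{ odd}}m_\pi.
\end{equation}
An even and an odd permutation in $S_3$ differ by a transposition. So the quotients of an even and an odd term are precisely the mixed cross-ratios of these six points. In particular the $m_\pi$ are monomials, and an even term never equals an odd term.

Group the six terms by their degree in $t$. The first equation in \eqref{eq:det} holds for each group separately. Hence each group has at least two terms, and a group with exactly two terms consists of terms of the same parity. As there are three even terms, we cannot have three groups. If there are two groups, the second equation in \eqref{eq:det} forces each of them to contain as many even as odd terms. One group then consists of one even and one odd term, which we have excluded. So all six terms have the same degree.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
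By Lemmas~\ref{lem:nonconstant} and~\ref{lem:three}, there is a non-constant mixed cross-ratio $[a,a';b,b']$ such that $\{a,a'\}$ is an entire linkage class. Let $\Gamma_1$ be the closure of the component of $\Gamma'\setminus\{v\}$ containing $a$ and $a'$, and let $\Gamma_2$ be the closure of the union of the other components. Put $X_i=H_1(\Gamma_i;\QQ)$. We check that this is a separation.

The two subgraphs meet only in $v$. So $X_1\oplus X_2=H_1(\Gamma';\QQ)$, which has codimension at most one in $X_\QQ$. They have no common edge, so all forms in $W$, and in particular those in $J_0$, vanish on $X_1\times X_2$.

It remains to compute the rank of $Q_1$ on $X_1\times X_2$. Choose a place $P$ with $\ord_P(t)>0$. For $\gamma\in X_1$ and $\gamma'\in X_2$, equation \eqref{eq:key} gives
\[
\ord_P(t)\,Q_1(\gamma,\gamma')=\sum_f\ell_P(f)\,r_f(\gamma)r_f(\gamma'),
\]
where only the edges $f$ of the tree replacing $v$ contribute. A cycle in $X_1$ enters and leaves this tree through $a$ and $a'$ only. On $X_1$, each of these $r_f$ is therefore a multiple of the weight of $a$, and the rank is at most one. It is not zero, by Lemma~\ref{lem:monomial} and the choice of the cross-ratio.
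\end{proof}

\end{document}
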